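\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\oL}{\overline{L}}
\newcommand{\oF}{\overline{\mathbb{F}}_q}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}
\newcommand{\dnorm}[1]{\lVert #1 \rVert}

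\begin{document}

\title[On periods of shtukas with two legs]{On periods of shtukas with two legs and special values of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Andr\'e's generalized period conjecture for rigid analytically trivial shtukas with two algebraically independent legs, over an arbitrary subfield of $\CC_\infty$. For more legs we prove it under a Diophantine condition on all but one of them. As an application, we obtain algebraic independence results for Tate algebra valued Eisenstein series of any rank at transcendental values of $t$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime power $q$. We write $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q((1/\theta))$, with $|\theta|=q$. The completed algebraic closure of $K_\infty$ is denoted by $\CC_\infty$, the algebraic closure of a subfield $L\subset\CC_\infty$ by $\oL$, and the Carlitz period by $\tilde\pi$. Let $\TT$ be the Tate algebra of power series in $t$ converging on the closed unit disk, with Gauss norm $\dnorm{\cdot}$. For a series or a matrix $f$, the twist $f^{(i)}$ is obtained by raising all coefficients to the power $q^i$.

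We call $\Psi\in\GL_r(\TT)$ a \textit{rigid analytic trivialization over $L$} if
\[
\Psi=\Phi\Psi^{(1)}\quad\text{for some }\Phi\in\GL_r(L(t)).
\]
Such a matrix is meromorphic on $\CC_\infty$. A point $\xi$ is \textit{regular} for $\Psi$ if every $\Phi^{(i)}$, $i\ge0$, is defined and invertible at $\xi$, and then $\Psi(\xi)\in\GL_r(\CC_\infty)$. Papanikolas \cite{Pap08} attached to $\Psi$ a Galois group $\Gamma_\Psi$, whose dimension is the transcendence degree of the entries of $\Psi$ over $L(t)$ (see \S2.2).

The periods of a $t$-motive are the entries of $\Psi(\theta)$. For $t$-motives over $\overline K$, Papanikolas deduced from the criterion of \cite{ABP04} that their transcendence degree over $K$ is $\dim\Gamma_\Psi$, and Chang \cite{Cha09} treated other algebraic points $\xi$. Another approach, through Mahler's method, is due to Denis \cite{Den06} and Fernandes \cite{Fer17}. Chang and Papanikolas \cite{CP12} then determined the relations among periods and quasi-periods of Drinfeld modules over $\overline K$. From their theorem Chen and Gezmi\c{s} \cite{CG21} derived the transcendence of the non-zero values of the rank $r$ false Eisenstein series $E_r$ at CM points.

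In these results both $L$ and $\xi$ are algebraic over $K$. This excludes most values of Drinfeld modular forms, and it excludes the generic shtukas of Drinfeld \cite{Dri87}, whose two legs are algebraically independent over $\FF_q$. For classical motives over transcendental fields, Andr\'e \cite[Ch.~23]{And04} conjectured that the field of definition and the periods together have transcendence degree at least the dimension of the motivic Galois group. For the Carlitz module, a related conjecture and partial results are found in \cite{Den95} and \cite{Pel17}. Our purpose is to prove an inequality of this kind with several independent legs, each of which contributes the full dimension of its Galois group.

Let us say that $\xi_1,\dots,\xi_n\in\CC_\infty$ have \textit{finite type} if the closure of the field they generate is locally compact and, for some $\kappa$, we have $|P(\xi_1,\dots,\xi_n)|\ge q^{-D^\kappa}$ for all $D\ge2$ and all non-zero polynomials $P$ over $\FF_q$ of degree at most $D$. By the product formula, a single element of $\CC_\infty\setminus\oF$ always has finite type. Our main result reads as follows.

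\begin{theorem}\label{T:1}
Let $\Psi_1,\dots,\Psi_s$ be rigid analytic trivializations over an arbitrary subfield $L$ of $\CC_\infty$ containing $\FF_q$. Let $\xi_1,\dots,\xi_s\in\CC_\infty$ be algebraically independent over $\FF_q$, with $\xi_j$ regular for $\Psi_j$. If $s\ge3$, assume that $\xi_1,\dots,\xi_{s-1}$ have finite type. Then
\[
\trdeg_{\FF_q}L\big(\xi_1,\dots,\xi_s,\Psi_1(\xi_1),\dots,\Psi_s(\xi_s)\big)\ \ge\ 1+\sum_{j=1}^s\dim\Gamma_{\Psi_j}.
\]
\end{theorem}

Nothing is assumed about the Galois groups. The case $s=1$, $\xi_1=\theta$ is the inequality for $t$-motives which Andr\'e's conjecture suggests. It is contained in our argument, but our concern is the case $s\ge2$. A shtuka on the projective line with algebraically independent legs $\xi_1,\xi_2$ is described by a matrix $\Phi_0\in\GL_r(L(t))$ which is defined and invertible away from the legs. If $\Phi_0$ has a trivialization $\Psi_0$, then both legs are regular for $\Psi=\Psi_0^{(1)}$. Thus $L$, the legs and the period matrices $\Psi(\xi_1)$, $\Psi(\xi_2)$ always have transcendence degree at least $1+2\dim\Gamma_\Psi$. The term $1$ cannot be replaced by the number of legs, because one leg may be a period at the other. Indeed, equality holds for $L=K$, $\Psi_1=\Psi_2=\prod_{i\ge1}(1-t/\theta^{q^i})$, $\xi_1=\theta$ and $\xi_2=\tilde\pi$.

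To state the application to modular forms, let $\zz=(z_1,\dots,z_r)^\intercal$, with $z_r=1$, be a point of the Drinfeld period domain $\Omega^r$, and let $\phi^\zz$ be its Drinfeld module. Let $\cP_\zz$ be the field generated over $K$ by the coefficients $g_1(\zz),\dots,g_{r-1}(\zz),\Delta_r(\zz)$, the periods and the quasi-periods of $\phi^\zz$. As in \cite{CG21}, let $\cF(\zz,t)$ be the matrix of twisted Anderson generating functions, $\mathcal E_\zz(1,t)$ the vectorial Eisenstein series of weight one, and $\EE_r(\zz,t)$ the deformation of $E_r(\zz)$. They are continued meromorphically in $t$ (see \S6).

\begin{theorem}\label{T:2}
Let $\zz\in\Omega^r$, let $e$ be the rank of $\End(\phi^\zz)$ over $A$, and let $\xi\in\CC_\infty\setminus\overline K$.
\begin{itemize}
\item[(i)] We have $\trdeg_K\cP_\zz(\xi,\cF(\zz,\xi))\ge 2r^2/e$.
\item[(ii)] Suppose that $\zz$ has coordinates in $\overline K$, that $e=1$ and that $\xi$ is algebraic over $\cP_\zz$. Then the $r^2$ entries of $\cF(\zz,\xi)$ are algebraically independent over $\cP_\zz$, and so are the $r$ entries of $\mathcal E_\zz(1,\xi)$. In particular, $\EE_r(\zz,\tilde\pi)$ and $\EE_r(\zz,E_r(\zz))$ are transcendental over $\cP_\zz$.
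\end{itemize}
\end{theorem}

We now describe the proof and the plan of the paper. Mahler's method gives the inequality of Theorem \ref{T:1} only up to an error which grows with the transcendence degree of $L$. We show that the error stays bounded when all Taylor coefficients at the legs are adjoined, and that a bounded error for the Taylor coefficients forces the exact inequality for the values.

In \S2 we recall the necessary facts on trivializations, their prolongations in the sense of Maurischat \cite{Mau18}, and heights. In \S3 we prove a zero estimate which needs no Diophantine assumption on $L$. It uses Bautin's idea of considering the ideal of Taylor coefficients, taken up to integral closure as in \cite{HRT99}. In \S4 we show that the kernels between the Galois groups of the prolongations are large, using the Galois action on Taylor expansions at roots of unity (compare \cite{MP22}). When the Galois representation has open image, these groups were determined by Maurischat and Namoijam \cite{MN26}. In \S5 we bound the error and prove Theorem \ref{T:1}. The last step differentiates the values themselves, an idea which goes back to Denis \cite{Den95} and was developed for periods in \cite{NP24}. The comparison of dimensions made there is in the spirit of Ax \cite{Ax71} and of Tougeron's arguments of infinite codimension \cite{Tou68}. Theorem \ref{T:2} is deduced in \S6.

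\begin{remark}
We expect Theorem \ref{T:1} to hold for $s\ge3$ without the finite type condition, but we have not been able to prove this. The condition is needed only for Lemma \ref{L:gap}.
\end{remark}

\section{Preliminaries and Background}

In \S\S2--4, $L$ is a finitely generated extension of $\FF_q$ in $\CC_\infty$, of transcendence degree $m\ge1$. We write ``trivialization'' for a rigid analytic trivialization over $L$, and $\log$ for the logarithm in base $q$.

\subsection{Normalized trivializations}
We call $\Psi$ \textit{normalized} if $\dnorm{\Psi-\Id}<1$. In this case let $b\in L[t]$ be the least common denominator of the entries of $\Phi$, with $b(0)=1$, and put $B=b\Phi$. We have $\dnorm{\Phi-\Id}<1$, and $b$ has no zero in the closed unit disk. Hence $\dnorm{b-1}<1$ and $\dnorm{B-\Id}<1$. The products
\[
\beta=b\,b^{(1)}b^{(2)}\cdots,\qquad \Psi^*=BB^{(1)}B^{(2)}\cdots
\]
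are entire normalized trivializations, and $\Psi=\beta^{-1}\Psi^*$.

\begin{lemma}\label{L:normal}
Let $\Psi$ be a trivialization. Its Taylor coefficients lie in $\oL$, and it is meromorphic on $\CC_\infty$. If $\xi$ is regular, there is a normalized trivialization $\Psi'$ over a finite extension $L'$ of $L$ such that, for all large $\nu$, we have $\Psi=W_\nu\Psi'^{(\nu)}$ with $W_\nu\in\GL_r(L'(t))$ defined and invertible at $\xi$.
\end{lemma}
\begin{proof}
Modulo any power of $t$, the system $Y^{(1)}=\Phi^{-1}Y$ is defined over $L$ and has finitely many solutions. So the Taylor coefficients lie in $\oL$. If $U$ is a sufficiently long truncation of $\Psi$, then $U\in\GL_r(\TT)$ and $\Psi'=U^{-1}\Psi$ is normalized. This gives the continuation. Take $W_\nu=\Phi\cdots\Phi^{(\nu-1)}U^{(\nu)}$. The zeros of $\det U$ lie outside the closed unit disk, so $\det U^{(\nu)}(\xi)\ne0$ for large $\nu$.
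\end{proof}

The relations of given degree among $t$ and the entries of $\Psi$ are the solutions of a linear system whose coefficients are polynomials in the Taylor coefficients of $\Psi$. Therefore the entries have the same transcendence degree over $L(t)$ as over $\CC_\infty(t)$. For the same reason, this number is unchanged when a field embedding is applied to the Taylor coefficients.

\subsection{Prolongations and their Galois groups}
For $n\ge1$, let $G_n\subset\GL_{rn}$ be the algebraic group with $G_n(R)=\GL_r(R[T]/T^n)$. The \textit{prolongation}
\[
\Psi_{[n]}:=\Psi(t+T)\bmod T^n\ \in G_n(\TT)
\]
is again a trivialization. It is normalized if $\Psi$ is, and regular points for $\Psi$ are regular for it. Let $Z_n\subset G_n$ be its Zariski closure over $\oL(t)$. We apply the following result to the fields $\FF_q(t)\subset\oL(t)\subset\operatorname{Frac}\TT$.

\begin{theorem}[{\cite[Thm.~4.2.11]{Pap08}}]\label{T:torsor}
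There is a closed subgroup scheme $\Gamma_n\subset G_n$ over $\FF_q(t)$ such that $Z_n$ is a torsor under $\Gamma_n$ for right multiplication.
\end{theorem}

We put $\Gamma_\Psi=\Gamma_1$ and $N_n=\dim\Gamma_n=\dim Z_n$. For $M\ge n$, truncation maps $Z_M$ dominantly to $Z_n$, and hence $\Gamma_M$ onto $\Gamma_n$. Let $\cK_{n,M}$ be the reduced identity component of the kernel of $\Gamma_M\to\Gamma_n$ over $\overline{\FF_q(t)}$. Its dimension is $N_M-N_n$.

\begin{lemma}\label{L:coset}
Let $\xi\in L\setminus\oF$ be regular for $\Psi$, and regard $\cK_{n,M}$ as a group over $\oL$ through an embedding sending $t$ to $\xi$. Then the coset $\Psi_{[M]}(\xi)\cK_{n,M}$ is defined over the algebraic closure of $L(\Psi_{[n]}(\xi))$.
\end{lemma}
\begin{proof}
The closure of $Z_M$ over the discrete valuation ring $\oL[t]_{(t-\xi)}$ is flat. This ring contains $\FF_q(t)$, so $\Gamma_M$ acts on the closure. Its special fibre is defined over $\oL$, has dimension at most $N_M$ and contains $\Psi_{[M]}(\xi)$. The orbit $\Psi_{[M]}(\xi)\Gamma_M$ is therefore a union of irreducible components of the special fibre, and so is defined over $\oL$. The coset in question is an irreducible component of the fibre of this orbit above $\Psi_{[n]}(\xi)$.
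\end{proof}

\subsection{Heights}
Fix a transcendence basis $u=(u_1,\dots,u_m)$ of $L$. The prime divisors of $\mathbb P^m$ define an absolute Weil height $h$ over $\oL$, equal to the degree on $\FF_q(u)$. For a finite family $\alpha$ in $\oL$ we write $h(\alpha)$ for the height of the point $(1:\alpha)$. We call $\max\{[L(\alpha):L],h(\alpha)\}$ the \textit{size} of $\alpha$. Recall that a family of polynomials of degree at most $D$ in $\alpha$, with coefficients in $\oF$, has height at most $Dh(\alpha)$.

\begin{lemma}\label{L:relation}
There is a constant $C$ such that any $m+1$ elements of $\oL$ of size at most $H$, where $H\ge2$, satisfy a non-trivial polynomial relation over $\FF_q$ of degree at most $H^C$.
\end{lemma}
\begin{proof}
Put $H'=[L:\FF_q(u)]H$. Each element has a minimal polynomial over $\FF_q[u]$ of degree at most $H'$, whose coefficients have degree at most $H'^2$. Consider the $(n+1)^{m+1}$ monomials of degree at most $n$ in each element, and multiply them by the $n$-th powers of the $m+1$ leading coefficients. The results lie in an $\FF_q$-space of dimension at most $H'^{m+1}((m+1)nH'^2+1)^m$. They are linearly dependent once $n\ge(m+1)^mH'^{3m+1}$.
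\end{proof}

\begin{lemma}\label{L:lang}
Let $\Psi=\Phi\Psi^{(1)}$ be a trivialization and let $\zeta\in\FF_{q^d}$. Let $y_i$, $i\in\ZZ/d\ZZ$, be invertible matrices over an extension of $\oL$ with $y_{i+1}=\Phi(\zeta^{q^{i+1}})y_i^{(1)}$. Then their entries are separable algebraic over $L$. An automorphism over $L\FF_{q^d}$ acts by $y_i\mapsto y_ig^{(i)}$ with $g\in\GL_r(\FF_{q^d})$, and $h(y_i)$ is bounded in terms of $\Phi$ alone.
\end{lemma}
\begin{proof}
Iterating, we get $y_0=\Phi'y_0^{(d)}$ with $\Phi'\in\GL_r(L\FF_{q^d})$. This system is \'etale, and its invertible solutions are the matrices $y_0g$ with $g\in\GL_r(\FF_{q^d})$. Moreover $qh(y_i)\le h(y_{i+1})+C$ with $C$ depending only on $\Phi$. Choosing $i$ with $h(y_i)$ maximal gives the bound.
\end{proof}

\section{A zero estimate}

Let $\Psi_1,\dots,\Psi_s$ be normalized trivializations, with $b_j,B_j,\beta_j,\Psi_j^*$ as in \S2.1. Let $P$ be a polynomial over $\oL$ of degree at most $D_0$ in $t_1,\dots,t_s$ and of degree at most $D$, where $D\ge1$, in the entries of matrices $X_1,\dots,X_s$. We consider the entire function
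\begin{equation}\label{E:f}
f=\prod_{j=1}^s\beta_j(t_j)^D\cdot P\big(t_1,\dots,t_s,\Psi_1(t_1),\dots,\Psi_s(t_s)\big)=\sum_\gamma f_\gamma t^\gamma ,
\end{equation}
and write $|\gamma|$ for the total degree of $t^\gamma$.

\begin{theorem}\label{T:zero}
There are constants $C\ge1$ and $\rho<1$, depending only on $L$, $u$ and the $\Psi_j$, with the following property. Suppose that the family of coefficients of $P$ has size at most $H$, where $H\ge D_0+D+q$. Then for every integer $i\ge1$ we have
\[
|f_\gamma|\le\rho^i\dnorm f\qquad\text{whenever}\quad|\gamma|>D_0+CD\log(iH).
\]
\end{theorem}
\begin{proof}
We may assume $f\ne0$. Dividing $P$ by one of its coefficients, which at most doubles the size, we may assume that all of them have absolute value at most $1$. Fix finitely many non-zero elements $x_1,x_2,\dots$ of $L$ with $1>|x_1|\ge|x_2|\ge\cdots$, among which all non-zero coefficients of the $b_j-1$ and $B_j-\Id$ occur. Put $\rho=|x_1|$. The constants $C_1,\dots,C_4$ below depend only on $L$, $u$ and the $\Psi_j$.

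\textit{Step 1: A Noetherian ring containing the $f_\gamma$.}
Let $R_0$ be the $\FF_q$-algebra generated by the $x_a$, the coefficients of $P$, and a fixed finite set of generators of $L$ of absolute value at most $1$. Localize the normalization of $R_0$ at the prime ideal of elements of absolute value less than $1$, and let $R$ be the henselization of this local ring. Then $R$ is an excellent normal local domain. It embeds in the valuation ring of $\oL$, since that ring is henselian. Let $\mathfrak a\subset R$ be the ideal generated by the $x_a$.

Modulo any power of $t$, the system $Y=B_jY^{(1)}$ is \'etale over $R$ and has the solution $\Id$ modulo $\mathfrak a$. Hensel's lemma lifts this solution to $R$, and by uniqueness the lift is the truncation of $\Psi_j^*$. So the coefficients of $\Psi_j^*-\Id$ lie in $\mathfrak a$, and
\[
\Psi_j^*=B_j\cdots B_j^{(\nu-1)}\Psi_j^{*(\nu)}\equiv B_j\cdots B_j^{(\nu-1)}\pmod{\mathfrak a^{q^\nu}}.
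\]
The same holds for $\beta_j$. Since $f$ is a polynomial of degree at most $sD$ in the $\beta_j$ and the entries of the $\Psi_j^*$, we obtain $f_\gamma\in R$ and
\begin{equation}\label{E:decay}
f_\gamma\in\mathfrak a^{q^\nu}\qquad\text{if }|\gamma|>D_0+C_1D\nu .
\end{equation}

\textit{Step 2: Reduction to divisorial valuations.}
Choose $\gamma_0$ with $|f_{\gamma_0}|=\dnorm f$. Let $S$ be the normalization of the ring generated over $R$ by all $x_a/x_1$ and all $f_\gamma/f_{\gamma_0}$. The $f_\gamma$ generate a finitely generated ideal and $R$ is excellent, so $S$ is of finite type over $R$. Elements of $S$ have absolute value at most $1$. Thus it suffices to prove $f_\gamma/f_{\gamma_0}\in x_1^iS$ in the stated range, and this can be checked at the height one primes of $S$ containing $x_1$.

Let $\mathfrak P$ be such a prime and let $v$ be its valuation, scaled so that $v(x_1)=1$. Put $\mu=v(f_{\gamma_0})$. We claim that
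\begin{equation}\label{E:mu}
\mu\le H^{C_2}.
\end{equation}
Granting this, apply \eqref{E:decay} with the least $\nu$ such that $q^\nu\ge H^{C_2}+i$. We get $v(f_\gamma)\ge\mu+i$ for $|\gamma|>D_0+CD\log(iH)$, as required.

\textit{Step 3: Proof of \eqref{E:mu}.}
Let $\mathfrak p=\mathfrak P\cap R$. The residue field of $\mathfrak p$ is algebraic over that of $\mathfrak p\cap R_0$, and has transcendence degree $m-\operatorname{ht}\mathfrak p$ over $\FF_q$. By the dimension formula, the residue field of $\mathfrak P$ has transcendence degree $m-1$. It is algebraic over the field generated by the residues of the generators of $R_0$, of the $x_a/x_1$ and of the $f_\gamma/f_{\gamma_0}$.

By \eqref{E:decay}, the reduction $\bar f$ of $f/f_{\gamma_0}$ modulo $\mathfrak P$ is a non-zero polynomial of degree at most
\[
D':=D_0+C_1D(1+\log(\mu+1)),
\]
where we take $C_1\ge1$. Choose $d$ with $D'<q^d\le qD'$, and extend $v$ to $\oL$. By Step 1, the series $\beta_j$, $\Psi_j^*$ and $f$ converge $v$-adically on the closed unit polydisk. For $\zeta\in\FF_{q^d}^s$, let $f(\zeta)$ denote the $v$-adic sum. Lemma \ref{L:lang} applies to the $v$-adic values of $\beta_j$ and $\Psi_j^*$. It shows that $f(\zeta)$ lies in $\oL$ and has size at most $(HD')^{C_3}$.

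Since $q^d>D'$, there is $\zeta_0\in\FF_{q^d}^s$ with $\bar f(\zeta_0)\ne0$, that is, $v(f(\zeta_0))=\mu$. By interpolation, the coefficients of $\bar f$ lie in the field generated over $\FF_{q^d}$ by the residues of the $f(\zeta)/f(\zeta_0)$. Hence among these ratios, the $x_a/x_1$ and the generators of $R_0$, there are elements $\alpha_1,\dots,\alpha_{m-1}$ with algebraically independent residues. Lemma \ref{L:relation} gives a non-trivial relation
\[
\sum_{l,n}Q_{l,n}(\alpha_1,\dots,\alpha_{m-1})\,x_1^l f(\zeta_0)^n=0
\]
over $\FF_q$ of degree at most $(HD')^{C_4}$. A term with $Q_{l,n}\ne0$ has valuation $l+n\mu$, and two such terms must have the same valuation. Therefore $\mu\le(HD')^{C_4}$. As $D'\le H(1+C_1+C_1\log(\mu+1))$, this implies \eqref{E:mu}.
\end{proof}

\section{The groups $\cK_{n,M}$}

Let $Y$ be a set of points of $G_M$ over an algebraically closed field. Consider the polynomials $P(T,X)$ of degree less than $M$ in $T$ and at most $D$ in the entries of $X$. We denote by $\rk_D(Y)$ the rank of the linear conditions
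\[
P(T,y)\equiv0\pmod{T^M}\qquad(y\in Y)
\]
on the coefficients of $P$. This number is unchanged by left translation of $Y$ and by Frobenius twisting. For a variety it does not depend on the algebraically closed ground field. If $y$ is a generic point of a variety $Y$ over an algebraically closed field $k$, then
\begin{equation}\label{E:rank}
\rk_D(Y)=\dim_k\{P(T,y)\bmod T^M\ :\ P\in k[T,X],\ \deg_XP\le D\}.
\end{equation}

\begin{proposition}\label{P:kernel}
Let $\Psi$ be a normalized trivialization and put $N=\dim\Gamma_\Psi$. For every $n\ge1$ there is $c_0$ such that, for all $D\ge1$ and $M\ge c_0D$, we have
\[
\rk_D(\cK_{n,M})\ge D\binom{D+N}{N}.
\]
\end{proposition}
\begin{proof}
Let $C$ be the constant of Theorem \ref{T:zero} for $\Psi$, and put $c_0=2+C(nr^2+1)$. Fix $D$ and $M\ge c_0D$, and suppose that $\ell:=\rk_D(\cK_{n,M})$ is smaller than $D\binom{D+N}N$. Implied constants in this proof may depend on $D$ and $M$.

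Let $L'$ be a finite extension of $L$ such that $Z_M$ is defined over $L'(t)$. The schemes $Z_M$, $\Gamma_M$, $\cK_{n,M}$, and a set of coset representatives for $\cK_{n,M}$ in the kernel of $\Gamma_M\to\Gamma_n$, are described by finitely many algebraic functions of $t$. For all but finitely many $\zeta\in\oF$ we can specialize them at a place above $t=\zeta$. We obtain a closed set $Z_\zeta\subset G_M$ defined over $L'(\zeta)$ and subgroups $\cK_\zeta\subset\Gamma_\zeta$ of $G_M$ over $\oF$ such that:
\begin{itemize}
\item[(a)] $\Psi_{[M]}(\zeta)\in Z_\zeta$, and $y^{-1}y'\in\Gamma_\zeta$ for all $y,y'\in Z_\zeta$;
\item[(b)] $\cK_\zeta$ has index $O(1)$ in the kernel of $\Gamma_\zeta\to G_n$;
\item[(c)] $\rk_D(\cK_\zeta)\le\ell$.
\end{itemize}
Here (a) comes from Theorem \ref{T:torsor}. Property (c) holds because a basis of the polynomials vanishing on $\cK_{n,M}$ specializes to linearly independent polynomials vanishing on $\cK_\zeta$.

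Take such a $\zeta$ of large degree $d$ over $\FF_q$, and put $y_i=\Psi_{[M]}(\zeta^{q^i})$. By Lemma \ref{L:lang} and (a), the absolute Galois group of $L'(\zeta)$ acts by $\sigma y_i=y_ig_\sigma^{(i)}$, where $\sigma\mapsto g_\sigma$ is a homomorphism to $\Gamma_\zeta\cap G_M(\FF_{q^d})$. Let $\mathcal H$ be the subgroup of those $\sigma$ with $g_\sigma\in\cK_\zeta$, and let $L_\zeta$ be its fixed field. Since $G_n(\FF_{q^d})$ has at most $q^{dnr^2}$ elements, (b) gives
\[
[L_\zeta:L]=O(d\,q^{dnr^2}).
\]

Choose $N$ entries of $\Psi$ which are algebraically independent over $\CC_\infty(t)$. We look for a polynomial $P(t,X)$ of degree at most $Dd$ in $t$ and at most $D$ in $X$, involving only the corresponding entries of $X$, such that
\begin{equation}\label{E:system}
P(\zeta^{q^i}+T,\sigma y_i)\equiv0\pmod{T^M}\qquad(\sigma\in\mathcal H,\ 0\le i<d).
\end{equation}
There are $(Dd+1)\binom{D+N}N$ unknowns. As $\sigma y_i\in y_i\cK_\zeta^{(i)}$, the rank of the system is at most $d\ell$ by (c). So there is a non-zero solution. The group $\mathcal H$ permutes the equations, hence the reduced row echelon form of the system has entries in $L_\zeta$. These entries are ratios of minors, and $h(y_i)=O(1)$ by Lemma \ref{L:lang}. Thus we can choose $P\ne0$ over $L_\zeta$ with coefficients of height $O(d^2)$. For large $d$ their size is at most $H:=q^{d(nr^2+1)}$, and $H\ge Dd+D+q$.

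The function $f=\beta^DP(t,\Psi)$ is not zero. By \eqref{E:system} it vanishes to order at least $M$ at the $d$ points $\zeta^{q^i}$. On the other hand, the number of its zeros in the closed unit disk is the largest $\gamma$ with $|f_\gamma|=\dnorm f$. Theorem \ref{T:zero} therefore gives
\[
Md\le Dd+CDd(nr^2+1),
\]
which contradicts $M\ge c_0D$.
\end{proof}

\section{Taylor coefficients at the legs}

We keep the hypotheses of Theorem \ref{T:1} and write $\xi=(\xi_1,\dots,\xi_s)$. Note that $\xi_1,\dots,\xi_{s-1}$ have finite type in all cases.

\subsection{Reduction to a local field}

\begin{lemma}\label{L:local}
It suffices to prove Theorem \ref{T:1} when the $\Psi_j$ are normalized, $L$ is finitely generated and contains the $\xi_j$, and $L$ lies in a finite extension of $K_\infty$.
\end{lemma}
\begin{proof}
The absolute value is non-trivial on $\FF_q(\xi_1)$, so this field contains $w\ne0$ with $|w|<1$ and $|w\xi_j|<1$ for all $j$. Algebraic extensions of $L$ do not affect the assertion. By Lemma \ref{L:normal}, we may thus replace each $\Psi_j$ by a high twist of a normalized trivialization. Let $\delta$ bound the degrees of the $b_j$ and $B_j$. Twisting does not change these degrees, so we may assume that all coefficients $x_a$ of the $b_j-1$ and $B_j-\Id$ satisfy $|x_a|<|w|^\delta$. We may also assume that $L$ is generated by the $x_a$ and the $\xi_j$.

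Let $\mathcal O\subset\CC_\infty$ be the ring of values of power series over $\FF_q$ at the elements $w$, $w\xi_j$ and $x_a/w^\delta$. It is a complete Noetherian local domain of positive dimension. By the product expansions of \S2.1, the Taylor coefficients of $\Psi_j$ and the entries of $\Psi_j(\xi_j)$ are such values. Let $S\subset\mathcal O$ be the countable $\FF_q$-algebra generated by all the elements just mentioned.

By Cohen's theorem, $\mathcal O$ is finite over a power series ring $\FF_q[[Y_1,\dots,Y_n]]$. Each non-zero element of $S$ divides a non-zero element of this ring. The zero set of a non-zero power series in $(\theta^{-1}\FF_q[[\theta^{-1}]])^n$ is closed and nowhere dense. By Baire's theorem, there is a point at which none of these countably many series vanishes. Evaluation at this point extends to a local homomorphism $\iota$ from $\mathcal O$ to the valuation ring of a finite extension of $K_\infty$. It is injective on $S$, and so extends to the fraction field of $S$.

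Let $\Psi_j'$ be the normalized trivialization of $\iota(\Phi_j)$. Since $\iota$ is local, it is continuous and preserves the inequalities imposed above. Hence $\iota(\xi_j)$ is regular for $\Psi_j'$, we have $\Psi_j'=\iota(\Psi_j)$ coefficientwise, and $\Psi_j'(\iota\xi_j)=\iota(\Psi_j(\xi_j))$. Both sides of the inequality in Theorem \ref{T:1} are therefore unchanged.

Finally, let $s\ge3$. By local compactness, $\FF_q[[w]][w\xi_1,\dots,w\xi_{s-1}]$ is finite over $\FF_q[[w]]$. As $\iota(w)\ne0$, the map $\iota$ is injective on this ring and raises absolute values to a fixed positive power. So the finite type condition is preserved.
\end{proof}

From now on we are in the situation of Lemma \ref{L:local}, with $L\subset\bE=\FF((\varpi))$ for a finite field $\FF$. Let $\ord$ be the valuation of $\bE$ with $\ord\varpi=1$, and fix $c\ge0$ with $\ord\xi_j\ge-c$ for all $j$. For non-zero $P\in\FF[t_1,\dots,t_s]$ we put
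\[
\omega(P)=\ord P(\xi)+c\deg P .
\]
Then $\omega(P)\ge0$ and $\omega(PQ)=\omega(P)+\omega(Q)$.

\subsection{A bound for the number of relations}
The next lemma is proved by Gelfond's resultant argument.

\begin{lemma}\label{L:gap}
There is $\lambda\ge1$ such that, for infinitely many $D$, every non-zero $P\in\FF_q[t_1,\dots,t_s]$ of degree at most $D$ satisfies $\omega(P)\le D^\lambda$.
\end{lemma}
\begin{proof}
Choose $\kappa\ge1$ such that $\omega(R)\le D^\kappa$ for all $D\ge2$ and all non-zero $R\in\FF_q[t_1,\dots,t_{s-1}]$ of degree at most $D$. Put $\eta=3\kappa$ and $\lambda=\eta+2$. If only finitely many irreducible $P$ satisfy $\omega(P)>(\deg P+1)^\eta$, then every large $D$ has the required property, by additivity of $\omega$.

Otherwise, take such a $P$ of large degree. It involves $t_s$. Define $D>\deg P$ by $D^\eta<\omega(P)\le(D+1)^\eta$. Let $Q$ be irreducible of degree at most $D$ and not proportional to $P$. The resultant $R$ of $P$ and $Q$ with respect to $t_s$ is non-zero, and $R=UP+VQ$ with $R,U,V$ of degree at most $2D^2$. Hence
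\[
\min\{\omega(P),\omega(Q)\}\le(2D^2)^\kappa+3cD^2<D^\eta ,
\]
and so $\omega(Q)<D^\eta$. By factoring, we see that $\omega\le D(D+1)^\eta\le D^\lambda$ on all non-zero polynomials of degree at most $D$.
\end{proof}

Let $N_{j,n}$ be the dimension of the Galois group of $\Psi_{j,[n]}$. We put
\[
y_{j,n}=\Psi_{j,[n]}(\xi_j)=\Psi_j(\xi_j+T)\bmod T^n .
\]

\begin{theorem}\label{T:defect}
Let $m=\trdeg_{\FF_q}L$. For every $n\ge1$ we have
\[
\trdeg_{\FF_q}L(y_{1,n},\dots,y_{s,n})\ \ge\ \sum_{j=1}^sN_{j,n}-(2\lambda+2)m .
\]
\end{theorem}
\begin{proof}
Fix $n$, put $\Theta_j=\Psi_{j,[n]}$ and $N=\sum_jN_{j,n}$, and let $\mathfrak d$ be the left hand side. Implied constants may depend on $n$. Let $D_*$ be a large integer given by Lemma \ref{L:gap}, and put $D=\lfloor\sqrt{D_*}\rfloor$. Choose $Q=q^\nu$ with $D^{2\lambda+1}\le Q<qD^{2\lambda+1}$.

Let $V$ be the $\FF_q$-span of the monomials of degree at most $D$ in the entries of $\Theta_1(t_1),\dots,\Theta_s(t_s)$. These matrices depend on different variables, so $N$ of their entries are algebraically independent. Thus $\dim V\ge\binom{D+N}N$. We claim that the $\FF_q$-linear map $g\mapsto g^{(\nu)}(\xi)$ is injective on $V$.

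Let $0\ne g\in V$, and let $f$ be the entire function \eqref{E:f} attached to $g$ and the $\Theta_j$. Its coefficients lie in $\bE$. Expanding them in powers of $\varpi$, we write
\[
f=\varpi^a\sum_{i\ge0}P_i\varpi^i,\qquad P_i\in\FF[t_1,\dots,t_s],\quad P_0\ne0.
\]
Theorem \ref{T:zero}, with $D_0=0$ and $H=D+q$, gives $\deg P_i=O(D\log((i+1)H))$. For large $D$ we thus have $\deg P_i\le(i+1)D^{3/2}$ for all $i$. Now
\[
f^{(\nu)}(\xi)=\varpi^{aQ}\sum_{i\ge0}P_i^{(\nu)}(\xi)\varpi^{iQ}.
\]
In the sum, the term of index $i\ge1$ has valuation at least $i(Q-2cD^{3/2})$. The norm of $P_0^{(\nu)}$ from $\FF$ to $\FF_q$ has degree at most $[\FF:\FF_q]D^{3/2}\le D_*$. Hence the term of index $0$ has valuation at most $D_*^\lambda\le(D+1)^{2\lambda}$, which is less than $Q-2cD^{3/2}$. So $f^{(\nu)}(\xi)\ne0$, and the claim follows.

It remains to bound the dimension of the image. We have $\Theta_j=\Pi_j\Theta_j^{(\nu)}$, where $\Pi_j$ is the product of the first $\nu$ twists of the rational matrix attached to $\Theta_j$. So $\Theta_j^{(\nu)}(\xi_j)=\Pi_j(\xi_j)^{-1}y_{j,n}$. The entries of the $\Pi_j(\xi_j)^{-1}$ are quotients, with a common denominator, of polynomials of degree $O(Q)$ in fixed generators of $L$. After multiplication by the $D$-th power of this denominator, the image of $V$ lies in the span of products of a polynomial of degree $O(DQ)$ in these generators and a monomial of degree at most $D$ in the entries of the $y_{j,n}$. Therefore
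\[
\binom{D+N}N=O\big((DQ)^mD^{\mathfrak d}\big)=O\big(D^{(2\lambda+2)m+\mathfrak d}\big).
\]
Letting $D_*$ tend to infinity, we obtain the result.
\end{proof}

\subsection{From Taylor coefficients to values}
Let $\cD:\bE\to\bE[[\epsilon]]$ be the ring homomorphism $a(\varpi)\mapsto a(\varpi+\epsilon)$. Each coefficient of $\cD(a)$ depends continuously on $a$. We have $\cD(a)=a$ only for $a\in\FF$, and $\cD(a^{q^\nu})\equiv a^{q^\nu}$ modulo $\epsilon^{q^\nu}$. In particular
\[
T_j:=\cD(\xi_j)-\xi_j=c_j\epsilon^{a_j}+\cdots,\qquad c_j\ne0,\quad a_j\ge1 .
\]

\begin{proof}[Proof of Theorem \ref{T:1}]
Put $\mathcal V=L(\Psi_1(\xi_1),\dots,\Psi_s(\xi_s))\subset\bE$, $\mathfrak d=\trdeg_{\FF_q}\mathcal V$ and $N=\sum_jN_{j,1}$. We must show that $\mathfrak d\ge N+1$.

\textit{Step 1: A field over which the legs are independent.}
Let $L_1=L(c_1,\dots,c_s)$ and
\[
d_n=\sum_jN_{j,n}-\trdeg_{L_1}L_1(y_{1,n},\dots,y_{s,n}).
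\]
This sequence is non-decreasing by Lemma \ref{L:coset}, and bounded by Theorem \ref{T:defect}. Fix $n$ beyond which it is constant, and let $k$ be the algebraic closure of $L_1(y_{1,n},\dots,y_{s,n})$. Note that $\mathcal V\subset k$. For $M\ge n$ we have
\[
\trdeg_kk(y_{1,M},\dots,y_{s,M})=\sum_j(N_{j,M}-N_{j,n}).
\]
By Lemma \ref{L:coset}, each $y_{j,M}$ is therefore a generic point over $k$ of a coset of the group $\cK_{n,M}$ of $\Psi_j$. Moreover the fields $k(y_{j,M})$ are algebraically independent over $k$. As $k$ is algebraically closed, they are linearly disjoint over $k$.

\textit{Step 2: Leading coefficients.}
Fix an integer $c_0$ for which Proposition \ref{P:kernel} holds for this $n$ and all the $\Psi_j$. Let $D$ be large and put $M=c_0D$. The truncated series $P(T,y_{j,M})$, with $P\in k[T,X]$ and $\deg_XP\le D$, form a $k[T]$-module. By \eqref{E:rank} and Proposition \ref{P:kernel}, its dimension over $k$ is at least $D\binom{D+N_{j,1}}{N_{j,1}}$. This dimension is the sum, over $0\le i<M$, of the dimensions of the spaces of leading coefficients in order $i$. Multiplication by $T$ shows that these spaces increase with $i$. Hence the last one, $U_j\subset k(y_{j,M})$, satisfies
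\[
\dim_kU_j\ge c_0^{-1}\binom{D+N_{j,1}}{N_{j,1}} .
\]
For each $\alpha$ in a basis of $U_j$, choose $P_{j,\alpha}\in k[T,X]$ with
\[
P_{j,\alpha}(T,\Psi_j(\xi_j+T))=\alpha T^{M-1}+\cdots .
\]
Let $0\le i<D$, let each $\alpha_j$ run through the basis of $U_j$, and consider the series
\begin{equation}\label{E:products}
T_1^i\prod_{j=1}^sP_{j,\alpha_j}\big(T_j,\Psi_j(\xi_j+T_j)\big)\ \in\CC_\infty[[\epsilon]].
\end{equation}
Its order in $\epsilon$ is $ia_1+(M-1)\sum_ja_j$. Its leading coefficient is $\alpha_1\cdots\alpha_s$ times an element of $k^\times$. By linear disjointness, the series \eqref{E:products} are linearly independent over $k$ modulo $\epsilon^J$, where $J=(M+D)\sum_ja_j$. Their number is at least a positive constant times $D^{N+1}$.

\textit{Step 3: An upper bound.}
Let $S$ be a finitely generated $\FF_q$-algebra with fraction field $\mathcal V$. Let $\mathcal A$ be the $k$-subalgebra of $\CC_\infty[\epsilon]/\epsilon^J$ generated by $\cD(S)$. If $\mathfrak n$ is the kernel of the multiplication map $k\otimes_{\FF_q}S\to k$, then $\mathcal A$ is a quotient of $(k\otimes_{\FF_q} S)/\mathfrak n^J$. Since $k\otimes_{\FF_q} S$ has Krull dimension $\mathfrak d$, we get
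\[
\dim_k\mathcal A=O(J^{\mathfrak d})=O(D^{\mathfrak d}).
\]
The ring $\mathcal A$ is local with residue field $k$. It therefore contains $\cD(\mathcal V)$, and in particular the $T_j$.

We claim that $\mathcal A$ contains the entries of $\Psi_j(\xi_j+T_j)$. Choose $\nu$ with $q^\nu\ge J$, and put $\Pi=\Phi_j\cdots\Phi_j^{(\nu-1)}$. The entries of $\Psi_j^{(\nu)}$ are quotients of entire series whose coefficients are $q^\nu$-th powers in $\bE$. Modulo $\epsilon^J$, the map $\cD$ fixes these coefficients, so $\Psi_j^{(\nu)}(\xi_j+T_j)\equiv\cD(\Psi_j^{(\nu)}(\xi_j))$. Hence
\[
\Psi_j(\xi_j+T_j)\equiv\Pi(\xi_j+T_j)\cdot\cD\big(\Pi(\xi_j)^{-1}\Psi_j(\xi_j)\big)\pmod{\epsilon^J}.
\]
The first factor has entries in $L[[T_j]]$, and the second has entries in $\cD(\mathcal V)$. This proves the claim.

Thus $\mathcal A$ contains all the series \eqref{E:products}. By Step 2 we obtain $D^{N+1}=O(D^{\mathfrak d})$, and so $\mathfrak d\ge N+1$.
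\end{proof}

\section{Algebraic independence of the special values of Eisenstein series}

Let $\zz\in\Omega^r$, and put $L=K(g_1(\zz),\dots,g_{r-1}(\zz),\Delta_r(\zz))$. The matrix $\cF=\cF(\zz,t)\in\GL_r(\TT)$ has $(i,j)$-entry $\mathfrak s_i^{(j-1)}$, where
\[
\mathfrak s_i=\sum_{n\ge0}\exp_{\phi^\zz}\Big(\frac{z_i}{\theta^{n+1}}\Big)t^n .
\]
We use the following facts from \cite[Sec.~2, 3 and 5]{CG21}. The function $\mathfrak s_i$ has a simple pole at $t=\theta$ with residue $-z_i$, and
\begin{equation}\label{E:agf}
g_1(\zz)\mathfrak s_i^{(1)}+\dots+g_{r-1}(\zz)\mathfrak s_i^{(r-1)}+\Delta_r(\zz)\mathfrak s_i^{(r)}=(t-\theta)\mathfrak s_i .
\end{equation}
The period matrix $\mathrm P$ has first column $\zz$, and its other entries are the quasi-periods $\mathfrak s_i^{(j)}(\theta)$, $1\le j\le r-1$. Thus $\cP_\zz=L(\mathrm P)$. The Eisenstein series are given by
\begin{equation}\label{E:eis}
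\mathcal E_\zz(1,t)^\intercal=\frac{(1,0,\dots,0)\,\cF^{-1}}{t-\theta},\qquad
\EE_r(\zz,t)=-\frac{(\cF^{-1})_{11}}{\tilde\pi(t-\theta)},
\end{equation}
which also provides their continuation in $t$. Finally, if $Q_{11}$ is the $(1,1)$-cofactor of $\mathrm P$, then
\begin{equation}\label{E:legendre}
\tilde\pi^{q-1}=\pm\Delta_r(\zz)(\det\mathrm P)^{q-1},\qquad E_r(\zz)=\frac{Q_{11}}{\tilde\pi\det\mathrm P}.
\end{equation}

Put $\Psi_\zz=(\cF^\intercal)^{(1)}$. By \eqref{E:agf} we have $\Psi_\zz=\Phi_\zz\cF^\intercal$, where $\Phi_\zz$ has entries in $L[t]$ and determinant $\pm(t-\theta)/\Delta_r(\zz)$. So $\Psi_\zz$ is a trivialization over $L$ for which $\theta$ and all $\xi\notin\overline K$ are regular, and
\begin{equation}\label{E:fields}
L(\Psi_\zz(\theta))=\cP_\zz,\qquad L(\xi,\Psi_\zz(\xi))=L(\xi,\cF(\zz,\xi)).
\end{equation}
The next proposition is proved by the argument of \cite[Sec.~3]{CP12}, which we recall because $L$ need not be algebraic over $K$.

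\begin{proposition}\label{P:group}
We have $\dim\Gamma_{\Psi_\zz}\ge r^2/e$.
\end{proposition}
\begin{proof}
The coefficient sequences of the $\mathfrak s_i$ form a basis of the $\theta$-adic Tate module of $\phi^\zz$. An element $\sigma$ of the absolute Galois group of $L$ therefore acts on coefficients by $\sigma\Psi_\zz=\Psi_\zz g_\sigma^\intercal$, where $g_\sigma\in\GL_r(\FF_q[[t]])$ is its matrix on this module. All the matrices $\Psi_\zz g_\sigma^\intercal$ lie on the Zariski closure of $\Psi_\zz$ over $L(t)$.

By Pink's theorem \cite{Pin97}, for a Drinfeld module of generic characteristic over a finitely generated field, the Galois image contains an open subgroup of the centralizer of the endomorphism ring. This centralizer is open in an algebra of dimension $r^2/e$ over $\FF_q((t))$. Hence the Zariski closure of the set of $g_\sigma$ has dimension at least $r^2/e$.
\end{proof}

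\begin{proof}[Proof of Theorem \ref{T:2}]
Apply Theorem \ref{T:1} with $s=2$, $\Psi_1=\Psi_2=\Psi_\zz$, $\xi_1=\theta$ and $\xi_2=\xi$. Together with \eqref{E:fields} and Proposition \ref{P:group}, it gives (i).

In the situation of (ii), $\cP_\zz$ is generated over a finite extension of $K$ by $r^2$ elements, namely the $r$ coefficients and the $r(r-1)$ quasi-periods. Since $\xi$ is algebraic over $\cP_\zz$, part (i) shows that these elements and the $r^2$ entries of $\cF(\zz,\xi)$ are algebraically independent over $K$. The entries of $\cF(\zz,\xi)^{-1}$ are then algebraically independent over $\cP_\zz$, and by \eqref{E:eis} so are those of $\mathcal E_\zz(1,\xi)$.

By \eqref{E:legendre}, both $\tilde\pi$ and $E_r(\zz)$ are algebraic over $\cP_\zz$. In particular, \eqref{E:eis} shows that $\EE_r(\zz,\xi)$ is transcendental over $\cP_\zz$. As $\tilde\pi\notin\overline K$, we may take $\xi=\tilde\pi$, and so the $r^2$ generators above are indeed algebraically independent. By \eqref{E:legendre} again,
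\[
E_r(\zz)^{q-1}=\pm\frac{Q_{11}^{q-1}}{\Delta_r(\zz)(\det\mathrm P)^{2(q-1)}}
\]
is a non-constant rational function of these generators. Hence $E_r(\zz)\notin\overline K$, and we may also take $\xi=E_r(\zz)$.
\end{proof}

\end{document}
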